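\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\EE}{\mathbb E}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cX}{\mathcal X}
\allowdisplaybreaks

\title[The Kolmogorov--Zakharov spectrum of a 3-wave system]{On the wave turbulence theory for a stochastic 3-wave equation -- The Kolmogorov--Zakharov spectrum at fixed coupling}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The main prediction of wave turbulence theory is that a nonlinear wave field develops the \emph{Kolmogorov--Zakharov (KZ) spectrum}. We prove this prediction for a family of Hamiltonian 3-wave equations on $\mathbb T^3$, with dispersion relation $|k|^\alpha$ and $\alpha$ slightly larger than $3/2$. The equations are perturbed by a noise that conserves the energy of every thin frequency shell and is negligible, at high frequency, in comparison with the dispersion. \emph{No kinetic limit is taken}: the torus, the coupling and the noise are fixed, and the initial condition is an arbitrary smooth function. For every solution, the spectrum is asymptotic as $|k|\to\infty$ to $(\alpha^3/8\pi^5)^{1/2}P(t)^{1/2}|k|^{-3\alpha}$, where $P(t)\ge0$ is the rate of anomalous dissipation. For bounded data of high frequency, such as one plane wave, almost all of the energy is dissipated in this way. To the best of our knowledge, this is the first proof of a KZ spectrum for solutions of a wave equation, as opposed to a kinetic equation.
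\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Zakharov \cite{Zak} discovered that wave kinetic equations have power law solutions which carry a constant flux $P$ of energy towards high frequencies. For 3-wave interactions in dimension $d$, with an interaction coefficient of degree $m$, they read
\begin{equation}\label{KZ0}
n_k=C_{KZ}\,P^{1/2}|k|^{-m-d}.
\end{equation}
These \emph{Kolmogorov--Zakharov spectra} are what experiments on wave turbulence seek to measure, and they are a principal reason for studying kinetic equations \cite{Naz,ZLF}. When the tail of \eqref{KZ0} has finite energy, the expected scenario is that of \cite{FS,CN}. A smooth spectrum reaches $|k|=\infty$ in finite time. From then on energy is lost in the absence of viscosity, and the tail is given by \eqref{KZ0}, with $P$ the instantaneous rate of loss.

Rigorous work has treated two halves of this picture separately. The first is the derivation of kinetic equations in a limit where the strength $\lambda$ of the nonlinearity tends to zero and the domain becomes large. After \cite{LS,BGHS}, Deng and Hani obtained the 4-wave equation from the cubic Schr\"odinger equation, first for short kinetic times \cite{DH1} and then for as long as the kinetic solution stays regular \cite{DH2}. Forcing and damping are included in \cite{GH}. For 3-wave systems, Staffilani and Tran \cite{ST} and Hannani, Rosenzweig, Staffilani and Tran \cite{HRST} studied the homogeneous and inhomogeneous kinetic limits of a lattice Zakharov--Kuznetsov equation with a conservative noise; see also \cite{ACG}. None of these results concerns times at which energy flows to infinite frequency.

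The second half is the analysis of the kinetic equations. Soffer and Tran \cite{SoT} proved that energy escapes to infinity for isotropic 3-wave equations, and entropy methods for such equations are developed in \cite{ST2}. For the 4-wave equation, the KZ spectrum of the mass cascade is stable under small perturbations, by Collot, Dietert and Germain \cite{CDG} in the stationary setting and by Wang \cite{Wang} in the dynamical one. For dispersive equations themselves, Bedrossian \cite{Bed} obtained flux laws under sufficient conditions on the stationary solutions. Such laws do not identify the spectrum.

In this paper we prove \eqref{KZ0}, including the constant, directly for a wave equation. As in \cite{ST,HRST}, we start from a 3-wave Hamiltonian system with a conservative noise,
\begin{equation}\label{eq0}
\mathrm d a_k=-i\frac{\partial H}{\partial\bar a_k}\dd t+\text{noise},\qquad
H=\sum_k|k|^\alpha|a_k|^2+\sum_{k=l+m}V(l,m)\,\mathrm{Re}(\bar a_ka_la_m).
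\end{equation}
Here $k,l,m\in\mathbb Z^3\setminus\{0\}$, and $V=(|k||l||m|)^{\alpha-1}$ near the resonant manifold, in the spirit of \cite{MMT}. We first state the result informally. Assumptions (A), (B), (C) and the precise statement, Theorem \ref{main}, are in Section \ref{sec:main}.

\begin{theorem}[Informal statement]
Under Assumptions (A) and (B), every solution of \eqref{eq0} has a rate of anomalous dissipation $P(t)\ge0$, and, after averaging in $k$,
\[
|a_k(t)|^2\simeq\Big(\frac{\alpha^3}{8\pi^5}\Big)^{1/2}P(t)^{1/2}\,|k|^{-3\alpha}\qquad\text{as }|k|\to\infty .
\]
Under Assumption (C), with high probability, $\int P\dd t$ is almost the whole initial energy.
\end{theorem}

The small parameter is supplied by the cascade. A field of unit energy at frequency $K$ has effective nonlinearity $\lambda_K\approx K^{-3/4}$, and sees a torus that is $K$ wavelengths wide. Our noise has the following properties, which should be compared with the criteria of \cite{HRST}.
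\begin{itemize}
\item[(i)] \emph{It neither injects energy nor drives a cascade.} It conserves, pathwise, the quadratic energy of each spherical shell of radius $K$ and width about $K^{1/3}$.
\item[(ii)] \emph{It is weak in comparison with the dispersion.} The ratio of the two rates is $K^{-\delta}$. This is a small power of $\lambda_K$, as in \cite{ST,HRST}.
\item[(iii)] \emph{It does not appear in the answer.} The exponent and the constant are those of the kinetic equation with exact resonances.
\end{itemize}
The result has the following limitations. The noise is essential to the proof, and, unlike that of \cite{HRST}, it randomizes the directions of the waves as well as their phases. The exponents lie in a small open set. The solutions are local in time, although they cover the cascade in the sense of Theorem \ref{main}(iv), and we do not claim that they are unique.

The proof has two main steps. First, we show that the triads of size $M$ obey the kinetic equation up to an error $O(M^{-c})$, uniformly in time and regardless of any blow-up that has taken place. The errors can therefore be summed over the infinite inertial range. Second, we prove an \emph{entropy inequality for the energy flux}, which holds for large data and tolerates these errors. It bounds the flux in $L^2_t$ uniformly in the scale, and forces it to become independent of the scale.

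Several tools are borrowed. The corrector in Section \ref{sec:flux} is an instance of the perturbed test function method \cite{PSV}. The use of the It\^o correction of a conservative noise as a damping in Duhamel's formula is familiar from \cite{FGL}. The cosine transform turns our collision operator into a square, as it does for the Markovian random coupling model of Burgers turbulence \cite{FLB,BPFS}. We define dissipation as a defect in the energy balance, following \cite{DR}. No theorem of \cite{ST,HRST} is used.

\section{Settings and main result}\label{sec:main}

\subsection{The stochastic 3-wave equation}
The torus $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$ has total measure one. All functions have mean zero, and sums run over nonzero wave vectors. Let $\omega_k=|k|^\alpha$. Fix a smooth function $\rho_0$ with values in $[0,1]$, equal to $0$ on $[0,1/8]$ and to $1$ on $[1/4,\infty)$, and set
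\[
\rho(l,m)=\rho_0\Big(\frac{|l+m|^2}{|l|^2+|m|^2}\Big),\qquad V(l,m)=\rho(l,m)\big(|l||m||l+m|\big)^{\alpha-1}.
\]
The factor $\rho$ removes the triads in which two short waves merge into a much longer one. It equals $1$ on all resonances $\omega_{l+m}=\omega_l+\omega_m$, so it does not affect the kinetic equation. We use the variables
\[
\psi_k=\omega_k^{1/2}a_k,\qquad w_k=|k|^{-b}\psi_k,\qquad b=1-\alpha/2,
\]
and write $\psi=\sum\psi_ke^{ik\cdot x}$. The (quadratic) energy is $E=\|\psi\|_2^2$. Hamilton's equations become $\dot\psi_k=-i\omega_k\psi_k+N_k(\psi)$, where
\[
N_k(\psi)=-i|k|^{\alpha-b}\Big(\frac12\sum_{l+m=k}\rho(l,m)w_lw_m+\sum_m\rho(k,m)w_{k+m}\bar w_m\Big).
\]

For $n\ge1$, let $r_n=n^{3/2}$ and $S_n=\{k:r_n\le|k|<r_{n+1}\}$. This shell has width $\approx r_n^{1/3}$ and $|S_n|\approx r_n^{7/3}$ elements. Fix $c_r>0$ and put, for $k,l\in S_n$,
\[
\gamma_k=c_r|k|^{\alpha-\delta},\qquad \Gamma_n=\sum_{k\in S_n}\gamma_k,\qquad c_{kl}=\Big(\frac{2\gamma_k\gamma_l}{\Gamma_n}\Big)^{1/2},\qquad E_n=\sum_{k\in S_n}|\psi_k|^2 .
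\]
Let $(G_{kl})_{k,l\in S_n}$ be independent Hermitian Brownian matrices, one for each shell, with $\mathrm dG_{kl}\,\mathrm d\bar G_{k'l'}=\delta_{kk'}\delta_{ll'}\dd t$. The precise form of \eqref{eq0} is
\begin{equation}\label{eq}
\mathrm d\psi_k=\big(-i\omega_k\psi_k+N_k(\psi)\big)\dd t+i\sum_{l\in S_n}c_{kl}\psi_l\circ\mathrm dG_{kl},\qquad k\in S_n .
\end{equation}
The diagonal part of the noise is a phase noise. The remaining part describes elastic scattering.

\medskip
\noindent{\bf Assumption (A) -- The exponents.} {\it With $\kappa=2\alpha-3$ and a small absolute constant $\delta_0$, we have $0<\delta\le\delta_0$ and $0<\kappa\le10^{-4}\delta$.}

\medskip
\noindent{\bf Assumption (B) -- The initial condition.} {\it The function $\psi^0=\psi(0)$ is deterministic and smooth, and $\|\psi^0\|_\infty\le R_0$. The constant $R_0$ is arbitrary.}

\medskip
\noindent{\bf Assumption (C) -- High frequency data.} {\it We have $\|\psi^0\|_2=1$, and $\psi^0_k=0$ for $|k|<K_0$.}
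\medskip

Fix a smooth radial function $\chi$, equal to $1$ for $|k|\le1$ and to $0$ for $|k|\ge2$. For dyadic $M\ge1$ let $\chi_{\le M}=\chi(\cdot/M)$ and $\chi_M=\chi_{\le M}-\chi_{\le M/2}$, with multipliers $P_{\le M}$ and $P_M$. Set
\[
\|\psi\|_*=\|\psi\|_2+\sup_KK^{-1/8}\|P_K\psi\|_\infty .
\]

\begin{definition}
A solution consists of a filtered probability space carrying $G$, a bounded stopping time $\tau$, and an adapted process $\psi$ with continuous Fourier coefficients, such that \eqref{eq} holds on $[0,\tau]$ for each $k$, and $\sup_{t\le\tau}\|\psi(t)\|_*<\infty$ almost surely.
\end{definition}

\begin{lemma}[Properties of the noise]\label{noise}
Let $\cA$ be the multiplier $-i\omega_k-\gamma_k$, and let $\theta_n=\Gamma_n^{-1}\sum_{l\in S_n}\gamma_l|\psi_l|^2$. Then $\mathrm d\psi=(\cA\psi+N(\psi))\dd t+\mathrm d\cM$, where the $\cM_k$ are local martingales. Their brackets vanish between different shells, and for $k,l\in S_n$,
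\begin{equation}\label{brackets}
\mathrm d[\cM_k,\bar\cM_l]=2\gamma_k\theta_n\delta_{kl}\dd t,\qquad \mathrm d[\cM_k,\cM_l]=-c_{kl}^2\psi_k\psi_l\dd t .
\end{equation}
We have $\dot E_n=2\,\mathrm{Re}\sum_{S_n}\bar\psi_kN_k$ and $|S_n|\theta_n=E_n(1+O(r_n^{-2/3}))$. On an enlarged space there are independent standard complex Brownian motions $\beta_k$ such that
\[
\mathrm d\cM_k=(2\gamma_k\theta_n)^{1/2}\mathrm d\beta_k+\mathrm d\cM_k',\qquad \sum_{k\in S_n}\mathrm d[\cM_k',\bar\cM_k']\lesssim r_n^{\alpha-\delta}\theta_n\dd t .
\]
\end{lemma}

\begin{proof}
The It\^o correction is $-\frac12\sum_lc_{kl}^2\psi_k=-\gamma_k\psi_k$, and \eqref{brackets} follows from the covariance of $G$. The matrix $(ic_{kl}G_{kl})$ is skew-Hermitian, so the noise conserves $E_n$. The relative variation of $\gamma_k$ on $S_n$ is $O(r_n^{-2/3})$.

Let $v$ be the unit vector in the direction of $(\gamma_l^{1/2}\psi_l)_{l\in S_n}$, or a fixed unit vector if $E_n=0$. Then $\mathrm d\cM_k=(2\gamma_k\theta_n)^{1/2}(i\,\mathrm dG\,v)_k$. With a new independent scalar complex Brownian motion $\beta'$, set $\mathrm d\beta=(1-vv^*)\,i\,\mathrm dG\,v+v\dd\beta'$. By L\'evy's theorem, $\beta$ is a standard complex Brownian vector. The difference $i\,\mathrm dG\,v-\mathrm d\beta=v(iv^*\mathrm dG\,v-\mathrm d\beta')$ has total quadratic variation $2\dd t$.
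\end{proof}

\subsection{The Kolmogorov--Zakharov prediction and main result}
Let $x_n=r_n^\alpha$. The distribution of energy in frequency is the measure $\mu_t=\sum_nE_n(t)\delta_{x_n}$. Given a test function $\varphi$ on $(0,\infty)$, put $f(x)=x\varphi(x)$, and $f_k=\omega_k\varphi(x_n)$ for $k\in S_n$. If $f$ is bounded, Lemma \ref{noise} gives
\begin{equation}\label{balance}
\langle\varphi,\mu_t\rangle-\langle\varphi,\mu_0\rangle=\sum_M\int_0^t\Phi_M(\varphi;\psi)\dd t',
\end{equation}
where
\[
\Phi_M(\varphi;\psi)=\sum_{k=l+m}\chi_M(k)V(l,m)(f_k-f_l-f_m)\,\mathrm{Im}(\bar a_ka_la_m).
\]
For smooth solutions, \eqref{balance} also holds with $\varphi=1$. In that case $E(t)=E(0)+W(t)$, where
\begin{equation}\label{W}
W(t)=\sum_M\int_0^t\Phi_M(1;\psi)\dd t'
\end{equation}
is the work of the nonresonant triads.

Wave kinetic theory replaces $\mathrm{Im}(\bar a_ka_la_m)$ by
\[
\pi V\,\delta(\omega_k-\omega_l-\omega_m)\,(n_ln_m-n_kn_l-n_kn_m).
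\]
Let $\nu=\kappa/\alpha$, $D(x,y)=f(x+y)-f(x)-f(y)$, and define $\tilde\chi_M$ by $\tilde\chi_M(\omega_k)=\chi_M(k)$. For an isotropic spectrum, this rule turns $\Phi_M$ into
\begin{multline}\label{CM}
\cC_M(\varphi;\mu)=\frac{\pi}{2\alpha}\iint(xy)^{\nu-1}\Big[(x+y)\tilde\chi_M(x+y)D(x,y)\\-2(x-y)_+\tilde\chi_M(x)D(x-y,y)\Big]\mu(\mathrm dx)\mu(\mathrm dy).
\end{multline}
Note that $\cC_M(1;\mu)=0$. The KZ solution with flux $P$ is $\mu(\mathrm dx)=(2\alpha P/\pi^3)^{1/2}x^{-1-\nu}\dd x$; see \eqref{square} below. Equivalently,
\[
n_k=C_{KZ}P^{1/2}|k|^{-3\alpha},\qquad C_{KZ}=\big(\alpha^3/8\pi^5\big)^{1/2}.
\]
We measure the error in the kinetic description by
\begin{gather*}
y_M(\varphi,t)=\int_0^t\big[\Phi_M(\varphi;\psi)-\cC_M(\varphi;\mu)\big]\dd t',\qquad
\Xi_M=\sup_{t\le\tau}\sup_{\|\varphi\|_M\le1}|y_M(\varphi,t)|,\\
\|\varphi\|_M=\sup_{0<x\le(100M)^\alpha}\big(|\varphi|+|x\varphi'|+|x^2\varphi''|\big).
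\end{gather*}

\begin{theorem}\label{main}
Suppose that Assumptions (A) and (B) hold.
\begin{itemize}[leftmargin=*]
\item[(i)] For every solution, $\sup_MM^{\delta/20}\Xi_M<\infty$ almost surely. In particular, \eqref{W} converges uniformly on $[0,\tau]$.
\item[(ii)] For every solution, there is almost surely a function $0\le P\in L^2(0,\tau)$ such that
\begin{equation}\label{defect}
E(t)=E(0)+W(t)-\int_0^tP\dd t',\qquad 0\le t\le\tau,
\end{equation}
and
\begin{equation}\label{KZ}
\lim_{K\to\infty}\int_0^\tau\Big|K^\kappa\sum_{|k|\ge K}\omega_k|a_k(t)|^2-\frac{4\pi}{\kappa}C_{KZ}P(t)^{1/2}\Big|^2\dd t=0 .
\end{equation}
Moreover, for every $g\in C_c^\infty(\mathbb R^3\setminus\{0\})$,
\begin{equation}\label{KZang}
K^\kappa\sum_kg(k/K)\,\omega_k|a_k|^2\longrightarrow C_{KZ}P^{1/2}\int_{\mathbb R^3}g(k)\,\omega_k|k|^{-3\alpha}\dd k
\end{equation}
in $L^2(0,\tau)$, in probability.
\end{itemize}
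Furthermore, for each $\varepsilon>0$ there is $T>0$, depending on $\psi^0$ only through $R_0$, with the following properties.
\begin{itemize}[leftmargin=*]
\item[(iii)] There is a solution with $\mathbb P(\tau=T)\ge1-\varepsilon$.
\item[(iv)] Let $0<t_0\le T$, and let Assumption (C) hold with $K_0$ large in terms of $t_0,\varepsilon,R_0$. For every solution, outside an event of probability $\varepsilon$, the inequality $\tau\ge t_0$ implies
\[
\int_0^{t_0}P\dd t\ge1-\varepsilon\qquad\text{and}\qquad E(t)\le\varepsilon\quad\text{for }t_0\le t\le\min(\tau,T).
\]
\end{itemize}
\end{theorem}

\begin{remark}
Parts (iii) and (iv) apply to $\psi^0=e^{ik_0\cdot x}$ with $|k_0|$ large. By \eqref{KZ}, the solution then fails to belong to $L^4(0,t_0;H^{\kappa/2})$. Thus a smooth solution becomes singular in finite time, and \eqref{KZ} describes its continuation.
\end{remark}

\section{Duhamel formula and moment bounds}\label{sec:duh}

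\subsection{Conventions}
In Sections \ref{sec:duh}--\ref{sec:flux} we assume that $\tau\le T$ and $\|\psi(t)\|_*\le R$ on $[0,\tau]$, with deterministic $T$ and $R$. We extend $\psi$ to $[0,T]$ by switching off $N$ after time $\tau$. Then $E\le R^2$ on $[0,T]$, and
\begin{equation}\label{duh}
\psi(t)=e^{t\cA}\psi^0+\int_0^te^{(t-u)\cA}N(\psi(u))\mathbf 1_{u<\tau}\dd u+Z(t),\quad Z(t)=\int_0^te^{(t-u)\cA}\dd\cM(u).
\end{equation}
Implicit constants may depend on the equation, on $R_0$ and $R$, and on an upper bound for $T$. We write $X\prec M^p$ if
\[
\|X\|_{L^r(\mathbb P)}\lesssim_rM^{p+C_0\delta}\qquad\text{for all }r<\infty .
\]
Here $C_0$ is an \emph{absolute} constant, which will increase finitely many times. In such bounds we may ignore logarithms, and replace $\alpha$ by $3/2$ and $b$ by $1/4$. A random function is called \emph{flat} if $\|P_K\psi\|_\infty\prec K^0$ for all dyadic $K$.

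On $|k|\approx K$, derivatives of order $j$ of the symbol of $e^{t\cA}$ are $O(K^{-j}(1+tK^\alpha)^je^{-ctK^{\alpha-\delta}})$. Taking $j\le4$ to bound the kernel in $L^1$, we get
\begin{equation}\label{semi}
\|e^{t\cA}P_K\psi\|_p\lesssim K^{4\delta}e^{-ctK^{\alpha-\delta}}\|P_K\psi\|_p,\qquad p=2,\infty .
\end{equation}

Write $N(\psi,\psi')$ for the symmetric real bilinear form of $N$. A smooth localization of $\rho$ to a region $|l|+|m|\approx K$ has a kernel that is bounded in $L^1$, uniformly in $K$. Also $|l+m|\approx|l|+|m|$ on the support of $\rho$. By H\"older's inequality,
\begin{equation}\label{bil}
\|P_KN(\psi,\psi')\|_p\lesssim K^{\alpha-b}\sum_{L,L'}(LL')^{-b}\|P_L\psi\|_p\|P_{L'}\psi'\|_\infty,\qquad p=2,\infty,
\end{equation}
where the sum is over $\max(L,L')\approx K$ and over $L\approx L'\gg K$. In particular, for flat $\psi$,
\begin{equation}\label{bil2}
\|P_KN(\psi)\|_\infty\prec K,\qquad \sup_{\|v\|_2\le1}\|P_KN(v,\psi)\|_2\prec K .
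\end{equation}

\subsection{Moment bounds}
\begin{lemma}\label{flat}
We have $\sup_{t\le T}\|P_K\psi(t)\|_\infty\prec K^0$. Moreover,
\[
\EE\sup_{t\le T}\sup_KK^{-1/8}\|P_K(\psi(t)-e^{t\cA}\psi^0)\|_\infty\to0\qquad\text{as }T\to0,
\]
uniformly for given $R_0$ and $R$.
\end{lemma}

\begin{proof}
Apply $P_K$ to \eqref{duh}. The first term is $O(K^{4\delta}R_0)$. Since $b>1/8$, \eqref{bil} gives $\|P_KN\|_\infty\lesssim K^{\alpha-b}R^2$ before time $\tau$. Hence the second term is $O(\min(K^{5\delta-b},TK^2))$.

By \eqref{brackets}, the quadratic variation of the integral defining $P_KZ(t,x)$ is at most
\[
C\int_0^tK^{\alpha-\delta}e^{-c(t-u)K^{\alpha-\delta}}\sum_n|S_n|\theta_n(u)\dd u\lesssim R^2 .
\]
The same calculation applies to increments. The Burkholder--Davis--Gundy inequality gives
\[
\|P_KZ(t,x)-P_KZ(t',x')\|_{L^r(\mathbb P)}\lesssim_r\min\big(1,K^2(|t-t'|^{1/2}+|x-x'|)\big).
\]
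We bound the minimum by the power $\delta/2$ of its second entry. As $Z(0)=0$, Kolmogorov's criterion bounds all moments of $\sup_{t\le T}\|P_KZ\|_\infty$ by $CK^\delta T^{\delta/8}$. Both claims follow.
\end{proof}

\subsection{Gaussian approximation}
For a large dyadic $M$, the key parameters are
\begin{equation}\label{param}
h=M^{-29/20},\qquad L_0=M^{49/50},\qquad M'\approx M^{9/8}\ \text{dyadic}.
\end{equation}
They satisfy $\gamma_kh\gtrsim M^{1/100}$ for $|k|\ge L_0/2$. Fix $t\in[h,T]$, put $t_-=t-h$ and $\vartheta_n=E_n(t_-)/|S_n|$, and define
\begin{equation}\label{gauss}
\psi_k^{G}=(e^{h\cA}\psi(t_-))_k+\int_{t_-}^te^{-(t-u)(i\omega_k+\gamma_k)}(2\gamma_k\vartheta_n)^{1/2}\dd\beta_k(u),\qquad k\in S_n .
\end{equation}
Conditionally on $\mathcal F_{t_-}$, the $\psi^G_k$ are independent Gaussians with circularly symmetric fluctuations. Their variances are
\begin{equation}\label{var}
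(1-e^{-2\gamma_kh})\vartheta_n\le2h\gamma_k\vartheta_n\lesssim h .
\end{equation}
For $|k|\ge L_0/2$, the mean is $0$ and the variance is $\vartheta_n$, up to errors that are smaller than any power of $M$. We shall ignore such errors.

\begin{lemma}\label{gaussian}
The function $\psi^G$ is flat, and $\|P_{\le M'}(\psi(t)-\psi^G)\|_2\prec M^{-13/40}$.
\end{lemma}

\begin{proof}
Flatness follows from \eqref{semi} and the proof of Lemma \ref{flat}. Write Duhamel's formula on $[t_-,t]$. By \eqref{bil2}, the nonlinear term contributes $\prec hM'\approx M^{-13/40}$. The formula for $\dot E_n$ gives in the same way
\begin{equation}\label{slow}
\sup_{t_-\le u\le t}\Big(\sum_{r_n\le4M'}|E_n(u)^{1/2}-E_n(t_-)^{1/2}|^2\Big)^{1/2}\prec M^{-13/40}.
\end{equation}
By Lemma \ref{noise}, the total quadratic variation of $\mathrm d\cM_k-(2\gamma_k\vartheta_n)^{1/2}\mathrm d\beta_k$ on $S_n$ is at most
\[
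Cr_n^{\alpha-\delta}\Big(r_n^{-4/3}E_n(u)+|E_n(u)^{1/2}-E_n(t_-)^{1/2}|^2\Big)\dd u .
\]
We integrate this against $e^{-c(t-u)K^{\alpha-\delta}}$ on each block $r_n\approx K$. The first term gives $K^{-4/3}\min(1,hK^{\alpha-\delta})\le h^{4/5}$, and the second is controlled by \eqref{slow}. Since $h^{2/5}\le M^{-13/40}$, the Burkholder--Davis--Gundy inequality concludes the proof.
\end{proof}

\section{Technical lemmata}\label{sec:tech}

\subsection{Trilinear estimates}
Fix $M$ and write $\Phi=\Phi_M(\varphi;\cdot)$. For $k=l+m$ let $\Omega=\omega_k-\omega_l-\omega_m$ and $\Upsilon=\gamma_k+\gamma_l+\gamma_m$. Define
\begin{align}
\cX(\psi)&=\int_0^\infty\Phi(e^{u\cA}\psi)\dd u=\sum_{k=l+m}\chi_M(k)V(l,m)(f_k-f_l-f_m)\,\mathrm{Im}\frac{\bar a_ka_la_m}{\Upsilon-i\Omega},\label{corr}\\
\Psi(\psi)&=D\cX(\psi)[N(\psi)].\notag
\end{align}
We use the letters $\Phi$ and $\cX$ also for the symmetric real trilinear forms.

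\begin{lemma}\label{tri}
Let $\psi$ and $\psi'$ be flat. After taking the supremum over $\|\varphi\|_M\le1$ and $\|v\|_2\le1$,
\begin{gather*}
|\cX(v,\psi,\psi')|\prec M^{-3/4},\qquad |D\Psi(\psi)[v]|\prec M^{1/4},\\
|\Psi(\psi)-\Psi(P_{\le M'}\psi)|\prec M^{-1/16}.
\end{gather*}
For a step function $\varphi=\mathbf 1_{[x_n,\infty)}$, the first two bounds hold with $M^{-1/2}$ and $M^{1/2}$.
\end{lemma}

\begin{proof}
In the variable $w$, the symbol of $\Phi$ is $\chi_M(k)\rho(l,m)(f_k-f_l-f_m)$. Split the three factors into dyadic blocks. All frequencies are $\lesssim M$ and two of them are $\approx M$. Let $L$ be the smallest.

A multiplier about which we know only that it is bounded can be handled by putting its factor and the factor $v$ in $L^2$, and the remaining one in $L^\infty$. For a step function this gives $|\Phi(v,\psi,\psi')|\prec M^{\alpha-2b}\prec M$. For $\|\varphi\|_M\le1$ we have $f_k-f(\omega_k)=O(|k|^{\alpha-2/3})$, so that $f_k$ may be replaced by $f(\omega_k)$ at a cost $\prec M^{1/3}$.

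Let $F$ be the kernel on $\mathbb R^3$ of the symbol $f(\omega_k)$, smoothly localized to $|k|\approx M$. After rescaling, this symbol is bounded in $H^2$, and $2>3/2+1/4$. By the Cauchy--Schwarz inequality,
\[
\int|F(x)|(1+M|x|)^{1/4}\dd x\lesssim M^\alpha .
\]
The analogous bound holds at frequency $L$. This bounds by $M^{\alpha-3b}$ all terms with $L\ge M/100$, and all terms in which $f$ acts on the lowest frequency.

In the remaining terms $\rho=1$, and $f(\omega_k)-f(\omega_l)$ is the symbol of the commutator of $F*$ with multiplication by the low frequency factor $w_L$. Since $\|w_L(\cdot+x)-w_L\|_p\lesssim(L|x|)^{1/4}\|w_L\|_p$, they are bounded by $M^\alpha(L/M)^{1/4}L^{-b}M^{-2b}$. Altogether, $|\Phi(v,\psi,\psi')|\prec M^{3/4}$.

By \eqref{semi}, the integral in \eqref{corr} gains a factor $M^{-3/2}$. This proves the bounds for $\cX$. Next,
\[
D\Psi(\psi)[v]=6\cX(N(v,\psi),\psi,\psi)+6\cX(v,N(\psi),\psi),
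\]
and only frequencies $\lesssim M$ of $N$ occur here. So \eqref{bil2} gives the bounds for $D\Psi$. Finally, frequencies of $\psi$ above $M'$ enter $\Psi$ only through the terms $L\approx L'\gtrsim M'$ of \eqref{bil}. They contribute $\prec M^{-3/4}M^{5/4}(M')^{-1/2}\approx M^{-1/16}$.
\end{proof}

If $\|\varphi\|_M\le1$, then $|\varphi(x_n)-\varphi(x_{n-1})|\lesssim1/n$. Hence a linear functional $\ell$ of the values $\varphi(x_n)$, $r_n\le100M$, satisfies
\begin{equation}\label{steps}
\sup_{\|\varphi\|_M\le1}|\ell(\varphi)|\lesssim\sum_{r_n\le100M}n^{-1}\big|\ell(\mathbf 1_{[x_n,\infty)})\big| .
\end{equation}

\subsection{Collision operator estimates}
We now compare $\cC_M$ with its resonance broadened version. Let $I(x,y)$ be the interval with endpoints $|x^{1/\alpha}\pm y^{1/\alpha}|^\alpha$. Let $A(z;x,y)$ be the value of $\chi_M\rho^2$ on a triad with $\omega_k=z$, $\omega_l=x$, $\omega_m=y$. Put $\cL(u)=\Upsilon/(\Upsilon^2+u^2)$, where $\Upsilon$ is evaluated at the frequencies $x,y,z$. Define
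\begin{align*}
I_+(x,y)&=\int_{I(x,y)}zA(z;x,y)\big(f(z)-f(x)-f(y)\big)\cL(z-x-y)\dd z,\\
I_-(x,y)&=\int_{I(x,y)}zA(x;z,y)\big(f(x)-f(z)-f(y)\big)\cL(x-z-y)\dd z,\\
\cC_M^\gamma(\varphi;\mu)&=\frac1{2\alpha}\iint(xy)^{\nu-1}\big[I_+(x,y)-2I_-(x,y)\big]\mu(\mathrm dx)\mu(\mathrm dy).
\end{align*}
Replacing $\cL$ by $\pi$ times the Dirac mass gives \eqref{CM}.

\begin{lemma}\label{reso}
Let $\|\varphi\|_M\le1$, $x\ge y$ and $r=(y/x)^{1/\alpha}$. The symmetrized kernels of $\cC_M^\gamma$ and $\cC_M$ are $O(M^{2\kappa}r^{2-\alpha})$, and their difference is $O(M^{-\delta/15})$.
\end{lemma}

\begin{proof}
Put $X=M^\alpha$. The kernels vanish unless $x\approx X$. On the supports, $\Upsilon\approx XM^{-\delta}$. We have $|f(z)|\lesssim z$, $|f'|\lesssim1$, $|f''(z)|\lesssim1/z$, and
\[
(xy)^{\nu-1}\lesssim M^{2\kappa}r^{-\alpha}X^{-2}.
\]
The symmetrized bracket is $Q=I_+(x,y)-I_-(x,y)-I_-(y,x)$. Let $Q^0$ be its value for exact resonances.

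\emph{Step 1: $|Q|+|Q^0|\lesssim r^2X^2$.} This is clear unless $r$ is small. For small $r$ we have $I_-(y,x)=0$, and $\rho=1$ in the two other terms. Write $I(x,y)=[x-d_-,x+d_+]$, so that $d_\pm\approx rX\gg y$ and $|d_+-d_-|\lesssim r^2X$. Substitute $z=x+u$ in $I_+$ and $z=x-u$ in $I_-$. Both integrands are then
\[
\Big[x\tilde\chi_M(x)\big(f'(x)u-f(y)\big)+O\big(|u|(|u|+y)\big)\Big]\cL_0(u-y),
\]
where $\cL_0$ is $\cL$ with $\Upsilon$ frozen at $z=x$. On the common range of integration the main terms cancel. Since $\int\cL_0=\pi$ and $\cL_0(u)\le1/|u|$, the remainders contribute $O(y^2+r^2X^2)$. The rest of the two ranges has length $O(r^2X)$. There $|u-y|\approx rX$, so the integrands are $O(X)$. The same expansion at $u=y$ gives $Q^0=O(y^2)$.

\emph{Step 2: $|Q-Q^0|\lesssim r^{-1}X^2M^{-\delta/2}$.} Each of the three integrals has the form $\int_{\mathbb R}\Theta(z)\cL(z-z_0)\dd z$. Here $\Theta$ vanishes outside $I(x,y)$, is $O(X)$-Lipschitz on $I(x,y)$, and satisfies $|\Theta(z)|\lesssim zX$. The resonant point $z_0$ is $x+y$, $x-y$ or $y-x$. For $\xi,\eta\ge0$,
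\[
(\xi+\eta)^\alpha-\xi^\alpha-\eta^\alpha\approx\min(\xi,\eta)(\xi+\eta)^{\alpha-1}.
\]
It follows that in the first two cases $z_0\in I(x,y)$, at distance $\gtrsim rz_0$ from the endpoints. In the third case $z_0\le0$. In every case, therefore,
\[
|\Theta(z)-\Theta(z_0)|\lesssim r^{-1}X^2\big(|z-z_0|/X\big)^{1/2}.
\]
Freezing $\Upsilon$ at $z=(z_0)_+$ changes $\cL$ by a relative amount $O((|z-z_0|/X)^{1/2})$. For frozen $\Upsilon$ we have $\int|u|^{1/2}\cL(u)\dd u\lesssim\Upsilon^{1/2}$, and Step 2 follows.

Step 1 proves the first claim. For the second, use Step 1 when $r\le M^{-\delta/6}$ and Step 2 otherwise. The result is $O(M^{2\kappa-(2-\alpha)\delta/6})$, which is $O(M^{-\delta/15})$ by Assumption (A).
\end{proof}

\section{Flux estimates}\label{sec:flux}

\begin{proposition}[The kinetic equation at scale $M$]\label{kin}
Under the conventions of Section \ref{sec:duh},
\[
\EE\,\Xi_M\lesssim\min(M^{-\delta/15},TM^C).
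\]
The same bound for $\varphi=1$, and Lemma \ref{flat}, hold uniformly in $M_0$ for the truncated equation in which $\rho(l,m)$ is replaced by $\rho(l,m)\chi_{\le M_0}(l+m)$.
\end{proposition}

\begin{proof}
The bound $TM^C$ is immediate from $E\le R^2$, so we may take $M$ large. All estimates below include the supremum over $\|\varphi\|_M\le1$.

\emph{Step 1: the corrector.} We have $D\cX(\psi)[\cA\psi]=-\Phi(\psi)$. By It\^o's formula, for $t\le\tau$,
\[
\int_0^t(\Phi-\Psi)(\psi)\dd t'=\cX(\psi^0)-\cX(\psi(t))+\int_0^tD\cX[\mathrm d\cM]+\frac12\int_0^tD^2\cX[\mathrm d\cM,\mathrm d\cM].
\]
By Lemmas \ref{flat} and \ref{tri}, the boundary terms are $\prec M^{-3/4}$, uniformly in $t$. Since $\gamma_k\theta_n\lesssim1$, the martingale has quadratic variation at most $C\int\|D\cX\|_2^2\dd t'$. By Lemma \ref{tri} and \eqref{steps}, its supremum is $\prec M^{-1/2}$.

The first bracket in \eqref{brackets} does not contribute to the last term, because $k\ne l,m$ in a triad. The second one requires $l,m\in S_n$ with $r_n\approx M$. The coefficient of $\bar\psi_k\psi_l\psi_m$ in $\cX$ is then $\prec M^{-3/4}$, while $c_{lm}^2\prec M^{3/2}/|S_n|$ and
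\[
\sum_{l,m\in S_n}|\psi_{l+m}\psi_l\psi_m|\le R|S_n|^{1/2}E_n .
\]
So the last term is $\prec M^{3/4-7/6}=M^{-5/12}$.

It remains to compare $\Psi(\psi(t))$ with $\cC_M(\varphi;\mu_t)$ at a fixed time. The times $t<h$ contribute $\prec hM^{1/4}$. Let $t\ge h$.

\emph{Step 2: passage to the Gaussian field.} By Lemmas \ref{gaussian} and \ref{tri},
\[
|\Psi(\psi(t))-\Psi(P_{\le M'}\psi^G)|\prec M^{-1/16}+M^{1/4-13/40}\prec M^{-1/16}.
\]
Let $\EE_-$ be the expectation conditional on $\mathcal F_{t_-}$, and let $\bar\Psi=\EE_-\Psi(P_{\le M'}\psi^G)$. The Gaussian Poincar\'e inequality in $L^r$, together with \eqref{var}, \eqref{steps} and Lemma \ref{tri}, gives
\[
|\Psi(P_{\le M'}\psi^G)-\bar\Psi|\prec h^{1/2}M^{1/2}\le M^{-1/5}.
\]

\emph{Step 3: Wick's rule.} Let $a$ now denote the amplitudes of $P_{\le M'}\psi^G$. Put $n_p=\EE_-|a_p|^2$ and $\epsilon_p=\omega_pn_p$, so that $\sum\epsilon_p\le2R^2$. The form $\Psi$ is obtained from \eqref{corr} by replacing $\bar a_ka_la_m$ with
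\begin{equation}\label{quartic}
i\bar B_ka_la_m-i\bar a_kB_la_m-i\bar a_ka_lB_m,
\end{equation}
where $B_k$ is the derivative in $\bar a_k$ of the cubic part of $H$.

In each term, one of the two displayed amplitudes has frequency $\approx M$, and is therefore centered. We integrate by parts in this Gaussian variable. It cannot be paired with the other displayed amplitude, since $k\ne l,m$. For example,
\[
\EE_-[\bar a_kB_la_m]=n_k\,\EE_-\Big[a_m\frac{\partial B_l}{\partial a_k}\Big]=V(l,m)n_kn_m+V(k,-m)\,n_k\,\EE_-[a_ma_{-m}].
\]
The two other terms are computed in the same way. Thus the mean of \eqref{quartic} is $iV(l,m)(n_ln_m-n_kn_m-n_kn_l)$, plus anomalous terms. In those, one factor $n_p$ is replaced by $\EE_-[a_pa_{-p}]=\EE_-a_p\,\EE_-a_{-p}$, which is negligible unless $|p|<L_0$. Apart from the anomalous terms,
\begin{equation}\label{pair}
\bar\Psi=\sum_{p,p'}J(p,p')\epsilon_p\epsilon_{p'},\qquad J(p,p')=\frac{\mathcal T(p,p')-2\mathcal T(p-p',p')}{\omega_p\omega_{p'}},
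\end{equation}
where, with $k=l+m$,
\[
\mathcal T(l,m)=\chi_M(k)V(l,m)^2(f_k-f_l-f_m)\frac{\Upsilon}{\Upsilon^2+\Omega^2}.
\]

\emph{Step 4: from sums to integrals.} On the support of $J$ we have $\max(|p|,|p'|)\approx M$. Let $L=\min(|p|,|p'|)$. Then $|f_k-f_l-f_m|\lesssim M^{\alpha-1}(L+M^{1/3})$, whence
\[
|J(p,p')|\prec(ML)^{-1/2}(L+M^{1/3}).
\]
The pairs in which $p$ or $p'$ lies in a shell with $r_n<L_0$ therefore contribute $\prec(L_0/M)^{1/2}+M^{-1/6}\prec M^{-1/100}$. The anomalous terms obey the same bound, by the Cauchy--Schwarz inequality.

In the other shells $\epsilon_p=E_n(t_-)/|S_n|$. We replace $f_k$ by $f(\omega_k)$, at a cost $\prec M^{-1/6}$. Then $J$ extends to real $|p|,|p'|\ge L_0/2$, with $|\nabla J|\prec L_0^{-1}$. The unit cubes centered in $S_n$ cover the corresponding annulus up to a symmetric difference of relative volume $O(r_n^{-1/3})$. Hence, for a Lipschitz function $g$,
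\begin{equation}\label{equi}
\Big|\frac1{|S_n|}\sum_{p\in S_n}g(p)-\frac1{4\pi}\int_{\mathbb S^2}g(r_n\varsigma)\dd\varsigma\Big|\lesssim r_n^{2/3}\|\nabla g\|_\infty .
\end{equation}
We may thus average $J$ over two spheres, at a cost $\prec M^{2/3}/L_0$.

For independent uniform directions, $|p\pm p'|$ has density $j/(2|p||p'|)$ at $j$, between $\big||p|-|p'|\big|$ and $|p|+|p'|$. With $x=\omega_p$, $y=\omega_{p'}$ and $z=j^\alpha$,
\[
\frac{(j|p||p'|)^{2\alpha-2}}{xy}\,\frac{j\dd j}{2|p||p'|}=\frac1{2\alpha}(xy)^{\nu-1}z\dd z .
\]
So the averaged sum is $\cC_M^\gamma$, evaluated on the restriction of $\mu_{t_-}$ to $[L_0^\alpha,\infty)$. By Lemma \ref{reso} and \eqref{slow}, we can restore the low shells and replace $t_-$ by $t$, at a cost $\prec M^{-1/100}$. We have shown that
\[
|\Psi(\psi(t))-\cC^\gamma_M(\varphi;\mu_t)|\prec M^{-1/100}.
\]
Choose $\delta_0$ so that $(C_0+1)\delta_0\le1/100$. The second claim of Lemma \ref{reso} completes the proof of the bound on $\Xi_M$.

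For the truncated equation, the multilinear forms acquire a smooth multiplier that is bounded uniformly in $M_0$. In \eqref{pair} and Lemma \ref{reso}, $\chi_M$ becomes $\chi_M\chi_{\le M_0}^2$, which satisfies the same bounds. The exactly resonant operator still vanishes for $\varphi=1$. The proof is otherwise unchanged.
\end{proof}

\section{Entropy estimates}\label{sec:ent}

This section is deterministic. Let $\mu_t$, $0\le t\le T$, be a measurable family of nonnegative measures on $[1,\infty)$, with bounded mass $E(t)$. For $s\in\mathbb R$, which plays the role of the logarithm of the frequency, set
\begin{gather*}
\varphi_0(x)=\frac{2(1-\cos x)}{x^2},\qquad\varphi_s(x)=\varphi_0(xe^{-s}),\qquad\zeta(x)=(1-\cos x)x^{\nu-1},\\
U(s,t)=\langle\varphi_s,\mu_t\rangle,\qquad q(s,t)=e^{\nu s}\int\zeta(xe^{-s})\mu_t(\mathrm dx),\qquad p=\frac{2\pi}\alpha q^2 .
\end{gather*}
We claim that
\begin{equation}\label{square}
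\sum_M\cC_M(\varphi_s;\mu_t)=-p(s,t).
\end{equation}
Indeed, without the cut-off, the symmetrized bracket in \eqref{CM} is
\[
F(x+y)+F(x-y)-2F(x)-2F(y),\qquad F(x)=x^2\varphi(x).
\]
For $F=1-\cos x\xi$ this equals $-2(1-\cos x\xi)(1-\cos y\xi)$. In a partial sum, and for $x\ge y$, the bracket is multiplied by $\tilde\chi_{\le M}(x)$, and there is the additional term $(\tilde\chi_{\le M}(x+y)-\tilde\chi_{\le M}(x))(x+y)D(x,y)$. That term is $O(y|D(x,y)|)=O_s(1)$. So \eqref{square} follows by bounded convergence.

Thus $U$ is the energy below the frequency $e^s$, and $p$ is the kinetic flux through that frequency. For the measure $x^{-1-\nu}\dd x$ on $(0,\infty)$ one has $q=\pi/2$ for all $s$, which explains the value of $C_{KZ}$.

\begin{proposition}[Approximate solutions have the KZ tail]\label{det}
Let $c_1=\delta/40$. Suppose that $\int x^2\mu_0(\mathrm dx)<\infty$ and that, for some bounded function $W$ with $W(0)=0$,
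\begin{equation}\label{Y}
Y(s,t):=U(s,t)-U(s,0)+\int_0^tp(s,t')\dd t'-W(t)=O(e^{-c_1s_+}).
\end{equation}
Then \eqref{defect} holds for some $0\le P\in L^2(0,T)$. If $\varphi\in C_c^\infty(0,\infty)$ or $\varphi=\mathbf 1_{[1,\infty)}$, then, as the real number $j$ tends to $\infty$,
\begin{equation}\label{conv}
\mu^j(\varphi):=e^{\nu j}\int\varphi(xe^{-j})\mu_t(\mathrm dx)\longrightarrow\Big(\frac{2\alpha P}{\pi^3}\Big)^{1/2}\int_0^\infty\frac{\varphi(x)}{x^{1+\nu}}\dd x\quad\text{in }L^2(0,T).
\end{equation}
\end{proposition}

\subsection{A nonlocal operator}
Let $\sigma=1+\nu$, and let $c_\sigma>0$ be the constant in the singular integral formula for $|\partial|^\sigma$ on $\mathbb R$. Define
\begin{gather*}
\mathsf k(u)=\frac{c_\sigma}2e^{3u}\Big(|1-e^u|^{-1-\sigma}+(1+e^u)^{-1-\sigma}-2e^{-(1+\sigma)u}\Big),\\
\cK g(s)=\mathrm{p.v.}\!\int\big(g(s)-g(s-u)\big)\mathsf k(u)\dd u .
\end{gather*}
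We have $\mathsf k(u)=\frac{c_\sigma}2|u|^{-1-\sigma}+O(|u|^{-\sigma})$ for $|u|\le1$, and $\mathsf k(u)=O(e^{-(1-\nu)|u|})$ for $|u|\ge1$. Let $\|g\|_{\beta,j}$ be the $C^\beta$ norm on $[j-2,j+2]$, $j\in\mathbb Z$. Since $\sigma\le13/12$, these kernel bounds give
\begin{align}
\|\cK g\|_{2/3,j}&\lesssim\sum_ie^{-|i-j|/2}\|g\|_{7/4,i},\label{K1}\\
\Big|\int g_1\cK g_2\dd s\Big|&\lesssim\sum_{i,j}e^{-|i-j|/2}\|g_1\|_{3/5,i}\|g_2\|_{3/5,j}.\label{K2}
\end{align}
The first is the usual H\"older estimate for an operator of order $\sigma$. In the second, the even singular part of the pairing is written as an integral of the product of two differences, which converges because $6/5>\sigma$.

\begin{lemma}\label{identity}
We have $q=e^{\nu s}\cK U$. Moreover $m_1:=\mathrm{p.v.}\int u\,\mathsf k(u)\dd u$ is bounded below by a positive absolute constant.
\end{lemma}

\begin{proof}
For an even function $F$, set
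\[
\mathcal DF=c_\sigma\,\mathrm{p.v.}\!\int_0^\infty\Big[\big(F(1)-F(\xi)\big)\big(|1-\xi|^{-1-\sigma}+(1+\xi)^{-1-\sigma}\big)+\frac{2F(\xi)}{\xi^{1+\sigma}}\Big]\dd\xi .
\]
For $F(\xi)=1-\cos x\xi$ this is $|\partial|^\sigma F(1)-|\partial|^\sigma F(0)=x^\sigma(1-\cos x)$. Divide by $x^2$ and let $x\to0$. The total coefficient of $F(\xi)$ is $O(\xi^{-3-\sigma})$ at infinity, so dominated convergence gives $\mathcal D(\xi^2)=0$. Now subtract $F(1)\xi^2$ from $F$, divide by $x^2$, and put $\xi=e^u$. We obtain
\[
\zeta(x)=\mathrm{p.v.}\!\int\big(\varphi_0(x)-\varphi_0(xe^u)\big)\mathsf k(u)\dd u .
\]
This proves the first claim. Integrating against $\mathrm dx/x$ gives $m_1=\int_0^\infty\zeta(x)\dd x/x$, which proves the second.
\end{proof}

\begin{lemma}[Coercivity]\label{coer}
There is an absolute constant $\lambda_0>0$ with the following property. Let $\nu\le\lambda_0/8$, $s_1\in\mathbb R$ and $\eta(s)=(1+e^{\lambda_0(s-s_1)})^{-1}$. Suppose that $\|g\|_{3/4,j}\lesssim\min(e^{j/2},e^{2\nu j})$, and set
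\[
\mathcal I(u)=\int\eta(s)|g(s)-g(s-u)|^2\dd s,\qquad\mathcal I_0=\int_0^2\mathcal I(u)\dd u .
\]
Then $\mathcal I(u)\lesssim(1+|u|)^2e^{2\lambda_0|u|}\mathcal I_0$, and
\[
\int\eta g\,\cK g\dd s\gtrsim\mathcal I_0+\int|\eta'|g^2\dd s .
\]
The constants in these two conclusions are absolute.
\end{lemma}

\begin{proof}
A translation by $u$ changes $\eta$ and $|\eta'|$ by at most a factor $e^{\lambda_0|u|}$. Hence $\mathcal I(-u)\le e^{\lambda_0|u|}\mathcal I(u)$, and
\[
\big|\mathcal I(u+v)^{1/2}-\mathcal I(u)^{1/2}\big|\le e^{\lambda_0|u|/2}\mathcal I(v)^{1/2}.
\]
Averaging over $v\in[0,1]$ gives $\mathcal I\lesssim\mathcal I_0$ on $[0,1]$, and iteration gives the first claim. Next,
\[
2\int\eta g\,\cK g\dd s=\int\mathcal I(u)\mathsf k(u)\dd u+\int g(s)^2\ \mathrm{p.v.}\!\int\big(\eta(s)-\eta(s+u)\big)\mathsf k(u)\dd u\dd s .
\]
Since $|\eta''|\le\lambda_0|\eta'|$, the inner integral in the last term is $|\eta'(s)|(m_1+O(\lambda_0))$.

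For $u>0$, the convexity of the second derivative of $\xi^{-1-\sigma}$ gives $\mathsf k(u)\ge3c_\sigma e^{-(1+\nu)u}$. Dropping the positive terms gives $\mathsf k(-u)\ge-c_\sigma e^{-(1-\nu)u}$. Therefore
\[
\int\mathcal I\,\mathsf k\dd u\ge c_\sigma\int_0^\infty\mathcal I(u)\,e^{-(1+\nu)u}\big(3-e^{(2\nu+\lambda_0)u}\big)\dd u .
\]
The last factor is at least $1$ for $u\le u_0:=(\log2)/(2\nu+\lambda_0)$. By the first claim, the range $u>u_0$ contributes $O(e^{-u_0/2}\mathcal I_0)$. It remains to take $\lambda_0$ small.
\end{proof}

We decrease $\delta_0$, if necessary, so that $\nu\le\lambda_0/8$.

\subsection{The entropy inequality}
For an exact solution we have $\partial_tq=-e^{\nu s}\cK p$. Lemma \ref{coer} then shows that $\int\eta e^{-\nu s}q^3\dd s$ decreases. The next lemma shows that the errors \eqref{Y} do not destroy this.

\begin{lemma}\label{entropy}
Under the hypotheses of Proposition \ref{det}, for every $A>0$,
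\[
\sup_{j\in\mathbb R}\int_j^{j+1}\|p(s)\|_{L^2_t}^2\dd s<\infty,\qquad\int_{-A}^A\int_{\mathbb R}\|p(s)-p(s-u)\|_{L^2_t}^2\dd s\dd u<\infty .
\]
\end{lemma}

\begin{proof}
Since $\mu_t$ has bounded mass and is supported in $[1,\infty)$, the definitions give, uniformly in $t$,
\[
\|U\|_{2,j}\lesssim1,\qquad\|q\|_{3/4,j}\lesssim\min(e^{j/4},e^{\nu j}),\qquad\|p\|_{3/4,j}\lesssim\min(e^{j/2},e^{2\nu j}).
\]
Let $(\phi_j)_{j\in\mathbb Z}$ be a smooth partition of unity by translates, subordinate to the intervals $(j-1,j+1)$. Let $\varrho_j$ be a mollifier of width $e^{-c_1j_+/4}$, and set $\cJ g=\sum_j\phi_j\,(\varrho_j*g)$. Define
\[
Y_1=(1-\cJ)\big(U(t)-U(0)\big)+\cJ Y,\qquad\tilde q=q-e^{\nu s}\cK Y_1,\qquad\tilde p=\frac{2\pi}\alpha\tilde q^2 .
\]
Then $U(t)-Y_1=U(0)-\int_0^t\cJ p\dd t'+W(t)$. As $\cK$ annihilates constants,
\begin{equation}\label{qt}
\partial_t\tilde q=-e^{\nu s}\cK\cJ p,\qquad\tilde q(0)=q(0),
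\end{equation}
in the sense of distributions. By \eqref{Y} and the standard estimates for mollifiers, $\|Y_1\|_{7/4,j}\lesssim e^{-c_1j_+/16}$. Together with \eqref{K1}, this gives
\begin{equation}\label{errors}
\begin{gathered}
\|\tilde q-q\|_{2/3,j}\lesssim e^{\nu j-c_1j_+/16},\qquad\|\tilde p-p\|_{2/3,j}\lesssim e^{2\nu j-c_1j_+/16},\\
\|\cJ p-p\|_{2/3,j}\lesssim e^{-c_1j_+/48}\min(e^{j/2},e^{2\nu j}).
\end{gathered}
\end{equation}

Let $\eta$ be as in Lemma \ref{coer}, and set $\mathcal S(t)=\frac{2\pi}{3\alpha}\int\eta e^{-\nu s}\tilde q^3\dd s$. By \eqref{qt},
\[
\mathcal S(T)-\mathcal S(0)=-\int_0^T\!\!\int\eta\tilde p\,\cK\cJ p\dd s\dd t=-\int_0^T\!\!\int\eta p\,\cK p\dd s\dd t+O(1).
\]
For the first equality, mollify $e^{-\nu s}\tilde q$ in $s$, use the chain rule, and pass to the limit with \eqref{K2}. The second follows from \eqref{K2} and \eqref{errors}, because $4\nu<c_1/48$ by Assumption (A). The term $O(1)$ is uniform in $s_1$.

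The hypothesis on $\mu_0$ gives $q(s,0)\lesssim e^{-|s|}$, so $\mathcal S(0)\le C$. Since $q\ge0$, we have $\tilde q^3\ge-|\tilde q-q|^3$, so $\mathcal S(T)\ge-C$ by \eqref{errors}. Lemma \ref{coer} with $g=p$ now shows that
\[
\int_0^T\Big(\mathcal I_0+\int|\eta'|p^2\dd s\Big)\dd t\le C,
\]
uniformly in $s_1$. The choice $s_1=j$ gives the first claim. Letting $s_1\to\infty$ in the bound for $\mathcal I(u)$ gives the second.
\end{proof}

\subsection{Proof of Proposition \ref{det}}
Let $p_j=\int_j^{j+1}p\dd s$ and $q_j=(\alpha p_j/2\pi)^{1/2}$. These are functions of $t$. By Lemma \ref{entropy}, they are bounded in $L^2_t$ and in $L^4_t$ respectively, and for each $A$,
\begin{equation}\label{const}
\int_{j-A}^{j+A}\Big(\|p(s)-p_j\|_{L^2_t}^2+\|q(s)-q_j\|_{L^4_t}^4\Big)\dd s\to0\qquad\text{as }j\to\infty .
\end{equation}

\emph{Step 1: the dissipation rate.} For each $t$, we have $U(s,t)\to E(t)$ as $s\to\infty$. By \eqref{Y}, $\int_0^tp_j\dd t'\to E(0)+W(t)-E(t)$. Hence $p_j$ converges weakly in $L^2_t$ to some $P\ge0$, and \eqref{defect} holds.

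Since $\zeta\gtrsim1$ on $[1,e^{3/2}]$, we have $\mu_t([e^j,e^{j+1}])\lesssim e^{-\nu j}q(s,t)$ for $j-\frac12\le s\le j$. Also $0\le1-\varphi_0(x)\lesssim\min(1,x^2)$. Summing geometric series gives
\begin{equation}\label{tail}
\|\mu_t([e^s,\infty))\|_{L^2_t}+\|E-U(s)\|_{L^2_t}\lesssim e^{-\nu s}\sup_j\|p_j\|_{L^1_t}^{1/2}.
\end{equation}

\emph{Step 2: the shape of the spectrum.} Let $\varphi\in C_c^\infty(0,\infty)$. By Fourier inversion, $x^{1-\nu}\varphi(x)=\int_0^\infty g(\xi)(1-\cos x\xi)\dd\xi$ for a Schwartz function $g$. Therefore
\[
\mu^j(\varphi)=\int_0^\infty g(\xi)\,\xi\,q(j-\log\xi)\dd\xi,\qquad\int_0^\infty\frac{\varphi(x)}{x^{1+\nu}}\dd x=\frac\pi2\int_0^\infty g(\xi)\,\xi\dd\xi .
\]
We use \eqref{const} for $|\log\xi|\le A$, and the first bound of Lemma \ref{entropy} elsewhere. This gives
\begin{equation}\label{shape}
\Big\|\mu^j(\varphi)-\frac2\pi q_j\int_0^\infty\frac{\varphi(x)}{x^{1+\nu}}\dd x\Big\|_{L^2_t}\to0 .
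\end{equation}
By \eqref{tail} and approximation from above and below, \eqref{shape} extends to $\varphi=\mathbf 1_{[1,\infty)}$.

\emph{Step 3: regularity in time.} Fix $\varphi\in C_c^\infty(0,\infty)$ with $\int\varphi\,x^{-1-\nu}\dd x=\pi/2$. Fourier inversion of $x^2\varphi$ gives $\varphi=\int g_1(s)\varphi_s\dd s$ with $|g_1(s)|\lesssim e^{-3|s|}$. Letting $x\to0$ shows that $\int g_1=0$. Hence $W$ drops out of \eqref{Y}, and, uniformly in $t$ and $\theta\ge0$,
\[
\mu^j(\varphi)\Big|_t^{t+\theta}=-e^{\nu j}\int_t^{t+\theta}\!\!\int g_1(s)\,p(j+s,t')\dd s\dd t'+O(e^{(\nu-c_1)j}).
\]
Together with \eqref{shape} and the Cauchy--Schwarz inequality, this yields
\begin{equation}\label{time}
\|p_j(\cdot+\theta)-p_j\|_{L^1(0,T-\theta)}\lesssim\theta e^{\nu j}+o(1),
\end{equation}
where $o(1)$ tends to zero as $j\to\infty$, uniformly in $\theta$.

\emph{Step 4: strong convergence.} Fix $0<\epsilon<1$. Set $\theta=\epsilon e^{-\nu j}$ and $j'=j+A$, where $e^{-\nu A}=\epsilon^2$. Let $[\,\cdot\,]_\theta$ denote the average over $[t,t+\theta]$, and write
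\[
p_j-P=\big(p_j-[p_j]_\theta\big)+[p_j-p_{j'}]_\theta+[p_{j'}-P]_\theta+\big([P]_\theta-P\big).
\]
We estimate in $L^1(0,T-\theta)$. The first term is $O(\epsilon)+o(1)$ by \eqref{time}. The second tends to zero by \eqref{const}, and the fourth because $\theta\to0$. For the third, \eqref{Y} and \eqref{defect} give
\[
\int_t^{t+\theta}(p(s)-P)\dd t'=\big(E-U(s)+Y(s)\big)\Big|_t^{t+\theta}.
\]
By \eqref{tail}, the third term is therefore $O(\theta^{-1}e^{-\nu j'})=O(\epsilon)$. The interval $(T-\theta,T)$ contributes $O(\theta^{1/2})$. As $\epsilon$ is arbitrary, $p_j\to P$ in $L^1(0,T)$. Hence $q_j\to(\alpha P/2\pi)^{1/2}$ in $L^2(0,T)$, and \eqref{shape} becomes \eqref{conv}. \qed

\section{The proof of the main theorem}

\emph{Proof of (i).} Stop the solution at the first time at which $\|\psi\|_*$ exceeds an integer $R>\|\psi^0\|_*$. The norm is lower semicontinuous in time, so the conventions of Section \ref{sec:duh} apply. By Proposition \ref{kin}, $\EE\sum_MM^{\delta/20}\Xi_M<\infty$ for the stopped solution. Almost surely, the stopping has no effect once $R$ is large. This proves the bound. The terms of \eqref{W} are $y_M(1,t)$, so that series converges uniformly.

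\medskip
\emph{Proof of (ii).} By \eqref{balance} and \eqref{square},
\begin{equation}\label{final}
U(s,t)-U(s,0)+\int_0^tp(s,t')\dd t'=\sum_My_M(\varphi_s,t).
\end{equation}
We have $\|\varphi_s-1\|_M\lesssim\min(1,M^{2\alpha}e^{-2s})$. By (i), almost surely,
\[
|Y(s,t)|=\Big|\sum_My_M(\varphi_s-1,t)\Big|\lesssim\sum_MM^{-\delta/20}\min(1,M^{2\alpha}e^{-2s})\lesssim e^{-\delta s_+/40}.
\]
So Proposition \ref{det} applies on $[0,\tau]$, and gives \eqref{defect}. Take $e^j=K^\alpha$ and $\varphi=\mathbf 1_{[1,\infty)}$ in \eqref{conv}. Since $r_{n+1}/r_n\to1$ and $\nu^{-1}(2\alpha/\pi^3)^{1/2}=4\pi C_{KZ}/\kappa$, we obtain \eqref{KZ}.

For \eqref{KZang}, stop the solution as above, take $M\approx K$, and let $\bar g$ be the spherical mean of $g$. For $t\ge h$, Lemma \ref{gaussian}, the Poincar\'e inequality with \eqref{var}, and the bounds \eqref{slow} and \eqref{equi} give
\[
\Big|\sum_kg(k/K)|\psi_k(t)|^2-\sum_n\bar g(r_n/K)E_n(t)\Big|\prec K^{-13/40}.
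\]
The times $t<h$ contribute $O(K^\kappa h^{1/2})$ to the norm in \eqref{KZang}. The claim now follows from \eqref{conv} with $\varphi(x)=\bar g(x^{1/\alpha})$.

\medskip
\emph{An a priori bound.} For every solution, $\|\psi(t)\|_*$ is almost surely continuous in $t$. Indeed $E$ is continuous by \eqref{defect}, and $K^{-1/8}\|P_K\psi\|_\infty\to0$ uniformly in $t$ by Lemma \ref{flat}. By \eqref{semi}, we can choose $R$, depending on $\psi^0$ only through $R_0$, such that
\[
R\ge3+\|\psi^0\|_2+\sup_{t,K}K^{-1/8}\|P_Ke^{t\cA}\psi^0\|_\infty .
\]
Stop the solution at time $T\le1$, or earlier if $\|\psi\|_*$ reaches $R$. Let $\Xi=\sum_M\Xi_M$. By Proposition \ref{kin}, $\EE\,\Xi\to0$ as $T\to0$. Given $0<\varepsilon'\le1$, Lemma \ref{flat} then allows us to choose $T$ so that the event
\begin{equation}\label{good}
\Xi\le\varepsilon',\qquad\sup_{t,K}K^{-1/8}\|P_K(\psi(t)-e^{t\cA}\psi^0)\|_\infty\le1
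\end{equation}
has probability at least $1-\varepsilon$. On this event $E(t)\le E(0)+W(t)\le E(0)+1$, so that $\|\psi\|_*\le R-1$. By continuity, the level $R$ is not reached on $[0,\min(\tau,T)]$.

\medskip
\emph{Proof of (iii).} In the truncated equation of Proposition \ref{kin}, finitely many shells interact, and the others evolve linearly and unitarily. It has a smooth solution up to the time $\tau_{M_0}$, defined as the minimum of $T$ and the first time at which $\|\psi\|_*=R$. For this solution $E(t)=E(0)+W(t)$ is an identity between finite sums. The preceding argument used only $\varphi=1$, so it gives $\mathbb P(\tau_{M_0}=T)\ge1-\varepsilon$ for all $M_0$, after decreasing $T$ if necessary.

Switch off the nonlinearity after $\tau_{M_0}$. For each $k$, the drift and the bracket of $\psi_k$ are bounded uniformly in $M_0$. Hence the laws of $((\psi_k)_k,G,\tau_{M_0})$ are tight. By Skorokhod's theorem we may assume that, along a subsequence, the stopping times converge to some $\tau$ and each coordinate converges uniformly, almost surely.

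Because $b>0$, the map $\psi\mapsto w$ is compact on $L^2$. So the nonlinear terms converge boundedly, for each $k$ and almost every $t$. The stochastic integrals are linear in finitely many coordinates, and pass to the limit by the usual martingale argument, in the filtration generated by $\psi$, $G$ and $\mathbf 1_{\tau\le t}$. Lower semicontinuity gives $\|\psi\|_*\le R$ on $[0,\tau]$. The limit is therefore a solution, and $\mathbb P(\tau=T)\ge\limsup\mathbb P(\tau_{M_0}=T)\ge1-\varepsilon$.

\medskip
\emph{Proof of (iv).} Suppose that \eqref{good} holds and that $\tau\ge t_0$. By \eqref{final}, for all $s$ and all $t\le t_0$,
\[
U(s,t)+\int_0^tp(s,t')\dd t'\le U(s,0)+C\varepsilon' .
\]
In particular $\sup_j\|p_j\|_{L^1(0,t_0)}\le C$, and \eqref{tail} gives $\int_0^{t_0}(E-U(s))\dd t\le Ce^{-\nu s}$. These constants are deterministic. Choose $e^s=K_0^{\alpha/2}$. By Assumption (C), $U(s,0)\le4K_0^{-\alpha}$. Hence there is $t_1\le t_0$ with
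\[
E(t_1)\le C\varepsilon'+4K_0^{-\alpha}+Ct_0^{-1}K_0^{-\kappa/2}.
\]
Since $P\ge0$ and $|W|\le\varepsilon'$, \eqref{defect} gives $E(t)\le E(t_1)+2\varepsilon'$ for $t_1\le t\le\min(\tau,T)$, and
\[
\int_0^{t_0}P\dd t\ge1-E(t_1)-\varepsilon' .
\]
We take $\varepsilon'$ to be a small multiple of $\varepsilon$, which fixes $T$, and then take $K_0$ large. This completes the proof. \qed

\begin{thebibliography}{99}
\bibitem{ACG} I. Ampatzoglou, C. Collot, P. Germain, \emph{Derivation of the kinetic wave equation for quadratic dispersive problems in the inhomogeneous setting}, arXiv:2107.11819.
\bibitem{BPFS} C. Bardos, P. Penel, U. Frisch, P.-L. Sulem, \emph{Modified dissipativity for a non-linear evolution equation arising in turbulence}, Arch. Rational Mech. Anal. 71 (1979).
\bibitem{Bed} J. Bedrossian, \emph{A note on cascade flux laws for the stochastically-driven nonlinear Schr\"odinger equation}, arXiv:2306.03251.
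\bibitem{BGHS} T. Buckmaster, P. Germain, Z. Hani, J. Shatah, \emph{Onset of the wave turbulence description of the longtime behavior of the nonlinear Schr\"odinger equation}, Invent. Math. 225 (2021).
\bibitem{CDG} C. Collot, H. Dietert, P. Germain, \emph{Stability and cascades for the Kolmogorov--Zakharov spectrum of wave turbulence}, arXiv:2208.00947.
\bibitem{CN} C. Connaughton, A. C. Newell, \emph{Dynamical scaling and the finite-capacity anomaly in three-wave turbulence}, Phys. Rev. E 81 (2010), 036303.
\bibitem{DH1} Y. Deng, Z. Hani, \emph{Full derivation of the wave kinetic equation}, Invent. Math. 233 (2023).
\bibitem{DH2} Y. Deng, Z. Hani, \emph{Long time justification of wave turbulence theory}, arXiv:2311.10082.
\bibitem{DR} J. Duchon, R. Robert, \emph{Inertial energy dissipation for weak solutions of incompressible Euler and Navier--Stokes equations}, Nonlinearity 13 (2000).
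\bibitem{FS} G. E. Falkovich, A. V. Shafarenko, \emph{Nonstationary wave turbulence}, J. Nonlinear Sci. 1 (1991).
\bibitem{FGL} F. Flandoli, L. Galeati, D. Luo, \emph{Quantitative convergence rates for scaling limit of SPDEs with transport noise}, J. Differential Equations 394 (2024).
\bibitem{FLB} U. Frisch, M. Lesieur, A. Brissaud, \emph{A Markovian random coupling model for turbulence}, J. Fluid Mech. 65 (1974).
\bibitem{GH} R. Grande, Z. Hani, \emph{Rigorous derivation of damped-driven wave turbulence theory}, arXiv:2407.10711.
\bibitem{HRST} A. Hannani, M. Rosenzweig, G. Staffilani, M.-B. Tran, \emph{On the wave turbulence theory for a stochastic KdV type equation -- Generalization for the inhomogeneous kinetic limit}, arXiv:2210.17445.
\bibitem{LS} J. Lukkarinen, H. Spohn, \emph{Weakly nonlinear Schr\"odinger equation with random initial data}, Invent. Math. 183 (2011).
\bibitem{MMT} A. J. Majda, D. W. McLaughlin, E. G. Tabak, \emph{A one-dimensional model for dispersive wave turbulence}, J. Nonlinear Sci. 7 (1997).
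\bibitem{Naz} S. Nazarenko, \emph{Wave Turbulence}, Lecture Notes in Physics 825, Springer, 2011.
\bibitem{PSV} G. C. Papanicolaou, D. Stroock, S. R. S. Varadhan, \emph{Martingale approach to some limit theorems}, Duke Univ. Math. Ser. III, 1977.
\bibitem{SoT} A. Soffer, M.-B. Tran, \emph{On the energy cascade of 3-wave kinetic equations: beyond Kolmogorov--Zakharov solutions}, Comm. Math. Phys. 376 (2020).
\bibitem{ST} G. Staffilani, M.-B. Tran, \emph{On the wave turbulence theory for a stochastic KdV type equation}, arXiv:2106.09819.
\bibitem{ST2} G. Staffilani, M.-B. Tran, \emph{Entropy structures and long-time relaxation for 3-wave kinetic equations}, arXiv:2605.10788.
\bibitem{Wang} J. Wang, \emph{Global stability of the Kolmogorov--Zakharov spectrum for the wave kinetic equation}, arXiv:2610.34359.
\bibitem{Zak} V. E. Zakharov, \emph{Weak turbulence in media with a decay spectrum}, J. Appl. Mech. Tech. Phys. 6 (1965).
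\bibitem{ZLF} V. E. Zakharov, V. S. L'vov, G. Falkovich, \emph{Kolmogorov Spectra of Turbulence I: Wave Turbulence}, Springer, 1992.
\end{thebibliography}

\end{document}
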